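\documentclass[10pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Res}{Res}

\begin{document}
\title{Growth in Thompson's group $F$ via the iterated kernel method}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count the elements of Thompson's group $F$ by their length in the two standard generators. We prove that the growth rate is exactly $(3+\sqrt5)/2$, as conjectured by Elder, Fusy and Rechnitzer. We also give an explicit expression for the growth series, and show that its analytic continuation has infinitely many poles. The series is therefore not rational, algebraic or D-finite. In fact it satisfies no algebraic differential equation.
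\end{abstract}

\maketitle

\section{Introduction}

The growth series of a finitely generated group counts its elements by word length. It is rational for many familiar groups, although Stoll~\cite{St} showed that it can be transcendental even for a nilpotent group. A long-standing test case is Thompson's group
\[
F=\langle x_0,x_1 \mid [x_0x_1^{-1},x_0^{-1}x_1x_0],\ [x_0x_1^{-1},x_0^{-2}x_1x_0^2]\rangle .
\]
The length of a single element of $F$ is well understood, through the formulas of Fordham~\cite{Fo}, Belk and Brown~\cite{BB}, and Guba~\cite{Gu}. Counting the elements of a given length has been harder. Burillo~\cite{Bu} found that the positive elements have a rational series. Guba~\cite{Gu} proved that the growth rate of the whole group is at least $(3+\sqrt5)/2=2.61803\ldots$. Elder, Fusy and Rechnitzer~\cite{EFR} computed $1500$ terms, deduced the upper bound $2.62167\ldots$, and conjectured that Guba's bound is exact. These are the strongest results known to us. In particular, we know of no earlier proof that the series is not rational.

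Our approach comes from lattice path enumeration. Melczer and Mishna~\cite{MM} proved that the five singular walk models in the quarter plane have non D-finite generating functions. They use the \emph{iterated kernel method}, which goes back to~\cite{BP,JPR,MR}. Repeated substitution of a root of the kernel gives a telescoping sum, successive terms bring new poles, and one proves that infinitely many of these poles survive in the total.

The elements of $F$ can also be read as quarter plane walks, as in the algorithm of~\cite{EFR}. Their kernel has genus one, and the iterates of its roots do not converge. We therefore lift the equations to $\C^*$ and split each right-hand side into two parts, one regular at $0$ and one at $\infty$. On each part the iteration converges, just as for a singular model. The poles that it produces are then found on other branches of the growth series.

Some of the supporting tools are also borrowed. The lifting of kernel equations to a cover of an elliptic curve is due to Fayolle, Iasnogorodski and Malyshev~\cite{FIM}, and Kurkova and Raschel~\cite{KR} used it to find infinitely many poles in the catalytic variables. Theta function parametrizations of kernels appear in~\cite{EP}. Our separation of variables is in the spirit of the decoupling functions of~\cite{BBR}; for its use with boundary weights in genus zero, see~\cite{Bo}.

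\subsection{Three questions about $F$}
Let $S_n$ be the number of elements of length $n$ with respect to $\{x_0^{\pm1},x_1^{\pm1}\}$, and let
\[
S(z)=\sum_{n\ge0}S_nz^n=1+4z+12z^2+36z^3+108z^4+314z^5+\cdots .
\]
We consider the following questions.
\begin{enumerate}
\item Is there an explicit expression for $S(z)$?
\item What is the asymptotic behaviour of $S_n$?
\item Does $S(z)$ satisfy a differential equation?
\end{enumerate}
Proposition~\ref{prop:formula} answers the first. The other two are answered by the theorems below. Recall that a series is \emph{D-finite} if it satisfies a nonzero linear differential equation with polynomial coefficients, and \emph{differentially algebraic} if there is a nonzero polynomial relation between $z$, the series and its derivatives.

\begin{theorem}\label{thm:rate}
There are constants $\kappa_F>0$ and $0<\tau<(3+\sqrt5)/2$ such that
\[
S_n=\kappa_F\Bigl(\frac{3+\sqrt5}{2}\Bigr)^n+O(\tau^n).
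\]
\end{theorem}

\begin{theorem}\label{thm:nature}
Infinitely many negative real numbers are poles of some branch of $S(z)$, so $S(z)$ is not D-finite. Moreover, $S(z)$ is not differentially algebraic.
\end{theorem}

Section~\ref{sec:explicit} derives the expression. Section~\ref{sec:asym} proves Theorem~\ref{thm:rate}, using only Section~\ref{sec:walks}. Section~\ref{sec:nature} proves Theorem~\ref{thm:nature}.

\section{An iterated kernel expression for the growth series}\label{sec:explicit}

Throughout, $u$ and $v$ are catalytic variables, and
\[
p=z^2,\quad c=1-p,\quad a=1-u,\quad b=1-v,\quad w=\frac{pc}{ab},\quad U=1-\frac uz,\quad V=1-\frac vz .
\]

\subsection{Forest diagrams as quarter plane walks}\label{sec:walks}
A \emph{diagram} is a pair of finite ordered forests of binary trees, called top and bottom, with the same positive number of leaves and with a pointer on one tree of each. Corresponding leaves form a \emph{column}, and adjacent columns are separated by a \emph{gap}. Internal nodes are called \emph{carets}. A \emph{common caret} is a pair of adjacent columns whose leaves are siblings in both forests. A diagram is \emph{reduced} if it has no common caret. It is \emph{minimal} if neither end column consists of two trivial trees without pointers.

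In each forest, a gap is \emph{interior} if it lies within a tree. Otherwise it has type $\sL$ or $\sR$, according to whether it is to the left or to the right of the pointer. A leaf \emph{opens} those carets of which it is the leftmost leaf. A column is \emph{active} if at least one of its two leaves opens a caret.

\begin{theorem}[Belk and Brown~\cite{BB}]
The elements of $F$ are in bijection with the minimal reduced diagrams. The length of an element is the sum of the costs of its gaps, given in Table~\ref{tab:cost}.
\end{theorem}

In~\cite{BB} the length is written as the number of carets plus a sum of gap weights. Each caret owns one interior gap, the one between its two subtrees, and Table~\ref{tab:cost} charges the caret to that gap, as is done in~\cite{EFR}.

\begin{table}[ht]
\begin{tabular}{l|cc|l}
Gap (top, bottom) & Next column inactive & Next column active & Step factor\\ \hline
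interior, interior & 2 & 4 & $p(c+w)/(uv)$\\
interior, $\sR$ & 1 & 3 & $z(c+w)/u$\\
interior, $\sL$ & 2 & 2 & $w/u$\\
$\sL,\sL$ or $\sR,\sR$ & 2 & 2 & $w$\\
$\sR,\sL$ & 1 & 1 & $w/z$
\end{tabular}
\medskip
\caption{Costs of gaps. The remaining cases follow by exchanging top with bottom and $u$ with $v$.}\label{tab:cost}
\end{table}

Let $T(z)$ count all reduced diagrams by cost. A superfluous column at either end costs $2$, so
\begin{equation}\label{eq:ST}
S=c^2\,T .
\end{equation}

We remove the condition of being reduced by inclusion--exclusion. Mark a set of common carets and contract each of them to one column. Such a column carries the factor $-p$ and counts as active. Summing over the markings, we find that $T$ is the total weight of \emph{all} diagrams under the following rules. A gap has weight $z^m$, where $m$ is its cost before an inactive column. A column which follows a gap from the first two rows of the table has weight $1-p^2=c(1+p)$ if it is inactive, and $p-p^2=cp$ if it is active. Every other column has weight $c$.

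Now read a diagram from left to right. After each column, let $h$ and $h'$ be the numbers of top and bottom carets which have been opened, but whose own gap has not been passed. The next gap is interior in the top forest exactly when $h>0$, and likewise for $h'$. A gap followed by a column opening $(i,i')$ carets is thus a step
\[
(h,h')\longmapsto\bigl(\max(h-1,0)+i,\ \max(h'-1,0)+i'\bigr).
\]
This is the \L ukasiewicz code of each forest, so pairs of forests correspond bijectively to walks ending at $(0,0)$. Record the position by $u^hv^{h'}$ and sum over $i,i'\ge0$. The first column contributes $c/(ab)=w/p$, and each step contributes the factor in Table~\ref{tab:cost}.

The pointers are recorded by the \emph{phase} of the walk, which is $\sL\sL$, $\sR\sL$, $\sL\sR$ or $\sR\sR$. Its first letter is $\sR$ once a top gap of type $\sR$ has been read, and its second letter does the same for the bottom. A walk starts in phase $\sL\sL$ and may end in any phase.

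\subsection{The kernel equations}
For $j=1,2,3$, write the generating function of the walks ending in phase $\sL\sL$, $\sR\sL$, $\sR\sR$ respectively as
\[
g_j+A_j(u)+B_j(v)+M_j(u,v).
\]
The four terms count walks ending at the origin, on the two open half-axes, and in the interior. By symmetry $B_1=A_1$, $B_3=A_3$ and $T=g_1+2g_2+g_3$. For small $z$ these series converge on $|u|,|v|\le1/2$, since at $u=v=1/2$ the total absolute weight of a step is $O(z)$.

Decompose a walk at its last step. The series $M_j$ drop out when the \emph{kernel}
\[
K(u,v)=uv-p(c+w)
\]
vanishes. In that case $z(c+w)/u=v/z$, and we are left with
\begin{align*}
g_1+A_1(u)+A_1(v)&=\tfrac wp+\tfrac wuA_1(u)+\tfrac wvA_1(v)+wg_1,\\
g_2+A_2(u)+B_2(v)&=\tfrac wuA_2(u)+\tfrac uz(A_1+B_2)(v)+\tfrac wz(g_1+g_2),\\
g_3+A_3(u)+A_3(v)&=\tfrac vz(A_2+A_3)(u)+\tfrac uz(A_2+A_3)(v)+wT.
\end{align*}
Put $g=g_1$, $\gamma=g_1+g_2$ and
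\[
\hat A(u)=A_2(u)+\gamma u/z,\qquad \hat B=A_1+B_2+\gamma,\qquad \hat C(u)=(A_2+A_3)(u)-\gamma+T(1-U/2).
\]
Then $\hat A(0)=0$, $\hat B(0)=\gamma$ and $\hat C(0)=T/2-\gamma$. On $K=0$ we have $1-w=c+U+V-UV$, so the equations become
\begin{align}
(1-w/u)A_1(u)+(1-w/v)A_1(v)&=(g+1/p)w-g,\label{eq:1}\\
(1-w/u)\hat A(u)+U\hat B(v)&=A_1(v)+g,\label{eq:2}\\
V\hat C(u)+U\hat C(v)&=\hat A(u)+\hat A(v)-cT-g.\label{eq:3}
\end{align}

Two more identities on $K=0$ separate the variables. Both follow by substituting $p^2c/(ab)=uv-pc$. The first is
\begin{equation}\label{eq:phi}
(1-w/u)(v-c)=\phi(u),\qquad\text{where}\quad \phi(u)=c\,\frac{u^2-(1+p)u+2p}{u(1-u)} .
\end{equation}
For the second, let $\mu=1-cg$ and $R(a)=(1-p\mu)(1-p/a)-a$. Then
\begin{equation}\label{eq:dec}
(u-c)(v-c)\bigl((g+1/p)w-g\bigr)=\mu(ab+p^2)+R(a)+R(b).
\end{equation}

\subsection{A parametrization of the kernel}
For $0<|Q|<1$, let $\theta(x)=\prod_{j\ge0}(1-Q^jx)(1-Q^{j+1}/x)$, so that $\theta(Qx)=\theta(1/x)=-\theta(x)/x$. Define
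\[
a(x)=\frac{q\,\theta(q)\theta(q^3)}{\theta(q^2)^2}\cdot\frac{\theta(x)\theta(1/x)}{\theta(qx)\theta(q/x)},\qquad b(x)=a(qx).
\]
Then $a(Qx)=a(1/x)=a(x)$ and $a(q^2)=1$. From now on $u,v,w,U,V$ are functions of $x$. The involution
\[
x^*=Q/(qx)
\]
exchanges $u$ and $v$.

\begin{lemma}\label{lem:param}
For small $p\neq0$ there are holomorphic functions $q=p^2(1+O(p))$ and $Q=p^7(1+O(p))$, real for real $p$, such that $K(u(x),v(x))=0$ for all $x$. They satisfy $q^7/Q^2=1+2p+O(p^2)$.
\end{lemma}

\begin{proof}
On $\C^*/Q^\Z$, both $uv$ and $1/(ab)$ have only simple poles, at $1$ and $1/q$. Hence $uv=\alpha_0+\alpha_1/(ab)$ for some constants $\alpha_0,\alpha_1$. The curve $K=0$ has this form, and it contains the points $(a,b)=(1,-p)$ and $(-p,-pc/(1+p))$. These two points determine the constants. So it suffices to solve
\[
-a(q^3)=p,\qquad a(q^3)/a(q^4)=(1+p)/(1-p).
\]
Put $q=t^2y$ and $Q=t^7y^3$, so that $a(q^3)=a(t)$ and $a(q^4)=a(ty)$. The two left-hand sides are holomorphic near $(t,y)=(0,1)$. They equal $ty(1+O(t))$ and $y(1+3t(y-1)+O(t^2))$. The implicit function theorem gives $t=p+O(p^2)$ and $y=1+2p+O(p^2)$. Finally, $y=q^7/Q^2$.
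\end{proof}

The product shows that, uniformly for $|p|^6/4\le|x|\le4|p|$,
\begin{equation}\label{eq:approx}
a(x)=\frac{(1-p)(1-x)^2(1-Q/x)^2}{(1-x/q)(1-Q/(qx))}\,\bigl(1+O(p^2)\bigr),
\end{equation}
with a holomorphic error factor. In particular $|u|\le1/2$ on the annulus
\[
\mathcal A=\{4|Q/q|\le|x|\le|q|/4\}.
\]
By \eqref{eq:approx} there are holomorphic functions
\[
\sigma=-p+O(p^2),\quad \rho=-z^5+O(z^6),\qquad\text{with}\quad u(\sigma)=c,\quad u(\rho)=z .
\]
By \eqref{eq:phi}, the two roots of $\phi$ are $u(q\sigma)=2p+O(p^2)$ and $u(\sigma/q)=1-p+O(p^2)$. So the zeros of $\phi(u(x))$ are the points $(q^{\pm1}\sigma)^{\pm1}Q^\Z$, and they are simple. At $x=\rho$ we have $v=z+O(z^2)$, and $K=0$ gives
\begin{equation}\label{eq:Vrho}
V(\rho)=p-w(\rho)=-2z^3+O(z^4).
\end{equation}
In particular $\rho\ne\rho^*$.

\subsection{Iterating the kernel}
Let $s$ be a solution of $u(s)=c$. The growth series itself corresponds to $s=\sigma$, and other choices will describe its other branches. Put
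\[
\cP=\{q,\ \rho,\ 1/\rho,\ q/s,\ qs/Q\}\cdot\{q^{-i}Q^{-j}: i,j\ge0\}.
\]
We call the points of $\cP$ \emph{outer} and those of $\cP^*$ \emph{inner}. Note that $Q/\cP=q\cP^*\subset\cP^*$. We assume that
\begin{equation}\label{eq:H}
\cP\cap\cP^*=\emptyset\qquad\text{and}\qquad qs,\ q^2\notin\cP\cup Q/\cP .
\end{equation}
This holds for $s=\sigma$ and small $z$, because then every outer point other than $\rho$ has modulus at least $|q|$.

All residues and integrals are taken with respect to $dx/x$, and $\oint$ includes the factor $1/(2\pi i)$. Let $\Gamma$ be a cycle with $0$ and $\cP^*$ inside and $\cP$ outside. A circle together with finitely many small loops will do.

Let $r$ be meromorphic on $\C^*$, with poles in $\cP\cup\cP^*$. It splits uniquely as
\[
r(x)=r^0+r^+(x)+r^-(x^*),
\]
where $r^0$ is constant, and $r^\pm$ are meromorphic on $\C$, vanish at $0$, and have their poles in $\cP$. Indeed, writing $r^*(x)=r(x^*)$, we have $r^-=(r^*)^+$ and
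\begin{equation}\label{eq:cauchy}
r^0=\oint_\Gamma r,\qquad r^+(y)=\oint_\Gamma \frac{y\,r(x)}{x-y}+\begin{cases}0&y\text{ inside }\Gamma,\\ r(y)&y\text{ outside }\Gamma.\end{cases}
\end{equation}
The iterated kernel sum of $r$ is the geometrically convergent series
\begin{equation}\label{eq:G}
G_r(x)=r^+(x)-r^-(qx)+r^+(q^2x)-r^-(q^3x)+\cdots .
\end{equation}
We set
\[
(\cL r)(x)=\tfrac12r^0+G_r(x)+G_r(Q/x),\qquad \cE r=(\cL r+\cL r^*)(q^2).
\]
The function $\cL r$ is invariant under $x\mapsto Q/x$, and its poles lie in $\cP\cup Q/\cP$.

\begin{lemma}\label{lem:iter}
We have $(\cL r)(x)+(\cL r^*)(qx)=r(x)$. Conversely, let $s=\sigma$ and let $z$ be small. Suppose that $X$ and $Y$ are holomorphic on the disc of radius $1/2$, apart from possible poles at $z$, and that $X(u)+Y(v)=r$ on $\mathcal A\cap q^{-1}\mathcal A$. Then, for some constant $\alpha$,
\[
X(u)=\cL r+\alpha\quad\text{and}\quad Y(u)=\cL r^*-\alpha\quad\text{on }\mathcal A.
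\]
In particular $X(0)+Y(0)=\cE r$.
\end{lemma}

\begin{proof}
The sums telescope:
\begin{equation}\label{eq:tel}
G_r(x)+G_{r^*}(qx)=r^+(x),\qquad G_{r^*}(x)+G_r(qx)=r^-(x).
\end{equation}
Adding the first identity at $x$ to the second at $x^*$ proves the first claim.

For the converse, write $X(u)$ and $Y(u)$, up to constants, as $G(x)+G(Q/x)$ and $H(x)+H(Q/x)$. Here $G$ and $H$ vanish at $0$ and are holomorphic on $|x|\le|q|/4$ except at $\rho$. Since $\rho\neq\rho^*$, the splitting of $r$ on $\mathcal A\cap q^{-1}\mathcal A$ is unique. So $G$ and $H$ satisfy \eqref{eq:tel}, and iteration gives $G=G_r$ and $H=G_{r^*}$. The last claim follows from $u(q^2)=0$.
\end{proof}

We shall need an integral form of $\cE$. Put
\[
\omega(x)=\frac{x}{x-1},\qquad \chi(x)=\sum_{n\ge0}(-1)^n\omega(q^nx),\qquad \ep(x)=\chi(x)+\chi(q/x)-\frac12 .
\]
From $\omega(x)+\omega(1/x)=1$ we get $\ep(qx)=\ep(1/x)=-\ep(x)$. Choose $\Gamma$ so that the points $q^{n+2}$ and $Qq^{n-2}$, $n\ge0$, are inside and their images under $*$ are outside. Then \eqref{eq:cauchy} gives
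\begin{equation}\label{eq:E}
\cE r=\oint_\Gamma r\,e,\qquad
e(x)=1-\chi\Bigl(\frac{q^2}x\Bigr)-\chi\Bigl(\frac xq\Bigr)-\chi\Bigl(\frac Q{q^2x}\Bigr)-\chi\Bigl(\frac{q^3x}Q\Bigr)=\ep(x)+\ep(x/Q).
\end{equation}
It follows that $e(qx)=e(Q/x)=-e(x)$.

As a first application, let $\Omega=\cE(1/(UV))$. On $|x|=|q|/2$ the integrand is $O(z)$, and the only pole on the wrong side of this circle is $\rho$. There $e=1+O(z)$ and $xU'(x)=-1+O(z)$. By \eqref{eq:Vrho},
\begin{equation}\label{eq:Omega}
\Omega=-\frac{1+O(z)}{2z^3}.
\end{equation}

\subsection{Summary: the formula}
Define, in order,
\begin{equation}\label{eq:formula}
\boxed{\begin{gathered}
f=\cL(ab+p^2),\qquad \mu=\frac{p}{f(s)},\qquad g=\frac{1-\mu}{c},\qquad \Phi=\mu f+R(a),\\
r_2(x)=\frac1U\Bigl(\frac{\Phi(qx)}{\phi(v)}+g(v-c)\Bigr),\qquad \Lambda=\cL r_2,\qquad r_3=\frac{\Lambda-\Lambda(qs)}{\phi(u)V},\\
\gamma=-\frac{\Lambda(qs)+(\cL r_2^*)(q^2)}{c},\qquad T[s]=\frac{2\gamma-g\Omega+2\,\cE r_3}{1+c\Omega}.
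\end{gathered}}
\end{equation}

We must check that $r_2$ and $r_3$ have their poles in $\cP\cup\cP^*$. The poles of $a$, $1/a$ and $1/U$ lie in $\cP\cup Q/\cP$. So do those of $1/\phi(u)$, except for the four points $q^{\pm1}s$ and $Q/(q^{\pm1}s)$. It is therefore enough that $\Phi$ and $\Lambda-\Lambda(qs)$ vanish at $q^{\pm1}s$.

We have $\Phi(s)=0$, because $R(p)=-p$. The sum $\Phi(x)+\Phi(qx)$ equals \eqref{eq:dec}, which vanishes when $u=c$ or $v=c$. Hence
\begin{equation}\label{eq:flip}
\Phi(q^{\pm1}x)=-\Phi(x)\qquad\text{whenever }u(x)=c,
\end{equation}
and so $\Phi(q^{\pm1}s)=0$. Next, Lemma~\ref{lem:iter} gives $\Lambda(x/q)-\Lambda(qx)=r_2(x/q)-r_2(x^*)$. Both terms on the right vanish at $x=s$, so $\Lambda(s/q)=\Lambda(qs)$.

\begin{prop}\label{prop:formula}
For small $z\ne0$, the growth series of $F$ is $S(z)=(1-z^2)^2\,T[\sigma]$.
\end{prop}

\begin{proof}
We apply Lemma~\ref{lem:iter} three times, starting from the combinatorial values of $g$ and $\mu=1-cg$.

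Multiply \eqref{eq:1} by $(u-c)(v-c)$, and use \eqref{eq:phi} and \eqref{eq:dec}. The lemma gives
\[
(u-c)\phi(u)A_1(u)=\mu f+R(a).
\]
The left side vanishes at $q\sigma\in\mathcal A$. By \eqref{eq:flip} the right side then vanishes at $\sigma$, so $\mu f(\sigma)=p$.

Multiplying \eqref{eq:2} by $(v-c)/U$ gives $\phi(u)\hat A(u)/U+(v-c)\hat B(v)=r_2$. The first term vanishes at $q\sigma$. Therefore
\[
\phi(u)\hat A(u)/U=\Lambda-\Lambda(q\sigma),\qquad (u-c)\hat B(u)=\cL r_2^*+\Lambda(q\sigma).
\]
The second equation at $x=q^2$ is the formula for $\gamma$. The first says that $r_3=\hat A(u)/(UV)$.

Finally, divide \eqref{eq:3} by $UV$. The lemma gives $T-2\gamma=2\hat C(0)=2\cE r_3-(cT+g)\Omega$. We conclude by \eqref{eq:Omega} and \eqref{eq:ST}.
\end{proof}

\section{Asymptotic enumeration}\label{sec:asym}

The dominant singularity can be located directly from the walks. Let $z_c=(3-\sqrt5)/2$.

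\begin{proof}[Proof of Theorem~\ref{thm:rate}]
Call a gap of type $(\sR,\sL)$ or $(\sL,\sR)$ a \emph{bridge}. All bridges in a diagram have the same type, and each costs $1$. Cutting reduced diagrams at their bridges gives
\begin{equation}\label{eq:renewal}
T=T_0+\frac{2zXY}{1-zI}.
\end{equation}
Here $T_0$ counts the diagrams without a bridge. The series $X$, $I$ and $Y$ count the pieces before the first bridge, between consecutive bridges, and after the last bridge, for bridges of type $(\sR,\sL)$. All four series have nonnegative coefficients and constant term $1$. No common caret contains a bridge, so each series is also a sum over walks without bridges, weighted as in Section~\ref{sec:walks}.

We first show that these four series have radius of convergence greater than $z_c$. Take $(u,v)=(5/8,1/3)$, so that $w=4pc$. Define
\[
\cV(0,0)=1,\qquad \cV(h,h')=u^hv^{h'}+v^hu^{h'}\quad\text{otherwise}.
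\]
From a given position, sum the weight of the step times the new value of $\cV$ over all steps which keep the phase and are not bridges. Table~\ref{tab:ratio} bounds the ratio of this sum to the old value of $\cV$. Its second and third rows use the inequality $(u^{h-1}+v^{h-1})/(u^h+v^h)\le552/289$ for $h\ge2$.

\begin{table}[ht]
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{l|l|c}
Position and next gap & Bound on the ratio & Upper bound at $z_c$\\ \hline
$h,h'\ge1$ & $\frac{24}{5}pc(1+4p)$ & $0.95$\\
$(h,0)$, $h\ge2$, type $\sR$ & $\frac{552}{289}zc(1+4p)$ & $0.99$\\
$(h,0)$, $h\ge2$, type $\sL$ & $\frac{552}{289}\,4pc$ & $0.96$\\
$(1,0)$, type $\sR$ & $\frac{24}{23}zc(1+7p)$ & $0.69$\\
$(1,0)$, type $\sL$ & $\frac{24}{23}\,7pc$ & $0.92$\\
$(0,0)$, not a bridge & $7pc$ & $0.88$
\end{tabular}
\medskip
\caption{Contraction of $\cV$. Each bound is increasing on $[0,z_c]$.}\label{tab:ratio}
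\end{table}

The step weights are drawn from a finite set of polynomials in $z$. So the contraction persists, with absolute values, on a complex neighbourhood of $[0,z_c]$. A step which changes the phase multiplies $\cV$ by a bounded factor, and a walk has at most two such steps. The four sums therefore converge uniformly on this neighbourhood. By Pringsheim's theorem their radii of convergence exceed $z_c$.

Next we show that $z_cI(z_c)=1$. Take $z=z_c$ and $(u,v)=(z,\,1-z-z^2)$. Then $w=z$. Also $z(c+w)=v$, since $1-2z-2z^2+z^3=(1+z)(1-3z+z^2)=0$. The four step factors within the phase $\sR\sL$ are
\[
p(c+w)/(uv),\qquad w/u,\qquad z(c+w)/v,\qquad w/z,
\]
and all of them equal $1$. Start a walk at the origin with a bridge, keep it in this phase, and stop it on its first return to the origin. The weighted sum of $u^hv^{h'}$ then equals $1$ at all times. We have $u,v<5/8$ and $uv<5/24$, so $u^hv^{h'}\le\cV(h,h')$. Hence the contribution of the walks not yet stopped tends to $0$, and $z_cI(z_c)=1$.

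The series $zI$ has nonnegative coefficients and linear term $z$. Thus $z_c$ is the only zero of $1-zI$ in $|z|\le z_c$, and it is simple. Since $X(z_c)Y(z_c)>0$, the theorem follows from \eqref{eq:ST} and \eqref{eq:renewal}.
\end{proof}

\section{The growth series is not differentially algebraic}\label{sec:nature}

Each outer pole of a right-hand side generates, through \eqref{eq:G}, an infinite sequence of poles of the solution. The function $T[s]$ can be singular when such a sequence meets a pole from the other side. We prove Theorem~\ref{thm:nature} in five steps, on the pattern of~\cite{MM}.

\begin{description}
\item[Step 1] Show that $T[Q^k\sigma]$ is a branch of $T$ for every integer $k$.
\item[Step 2] Find a region in which the possible poles of the $k$th branch can be listed.
\item[Step 3] Estimate the sums along the orbit of $\sigma$ in this region.
\item[Step 4] Compute the residues, and show that the poles do not cancel.
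\item[Step 5] Rescale the branches, and obtain a derivative of $\log\Gamma$ in the limit.
\end{description}

\subsection{Step 1: Infinitely many branches}
Write $\sigma_m=Q^m\sigma$.

\begin{prop}\label{prop:branches}
For every $k\in\Z$, the function $T_k=T[\sigma_k]$ is an analytic continuation of $T$.
\end{prop}

\begin{proof}
The discriminant of $abK$ with respect to $b$ is $a\Pi(a)$, where
\[
\Pi(a)=a(1-a-pc)^2-4p^2c(1-a),\qquad \Pi(p)=pc^2(1-6p+p^2).
\]
We use two paths from a small negative $z$. The first follows the real axis to $1-\sqrt2$, where $p=3-2\sqrt2$. The second follows a small circle to the positive imaginary axis, goes up this axis, follows a large circle to the positive real axis, and comes down to $1+\sqrt2$, where $p=3+2\sqrt2$.

\emph{The curve keeps genus one.} We check that $a\Pi(a)$ has simple roots on both paths. Note that $\Pi(0)\ne0$ there. Let $a_1$ be the root which is close to $4p^2$ for small $p$.
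\begin{itemize}
\item For small or large $|p|$, the root $a_1$ tends to $0$. The other two roots are $1-pc\pm2p^{3/2}(1+o(1))$.
\item For $0<p\le3-2\sqrt2$, the signs of $\Pi$ at $0,\ 1/3,\ 1-pc,\ 1$ alternate. So $a_1$ is the only root below $1/3$.
\item For $p>1$, we have $\Pi(0)>0>\Pi(1-pc)$. So there are three distinct real roots, and $a_1$ is the only negative one.
\item For $p<0$, all real roots lie in $(0,1)$. A multiple root $a$ would satisfy $pc=(1-a)(1-2a)$ and $p^2c=a^3(1-a)$. The first equation forces $a>1/2$ and $|p|<1/8$. Their quotient gives $|p|=a^3/(2a-1)>1/8$, a contradiction. By continuity, $a_1$ is the only real root.
\end{itemize}
The form $dx/x$ is a multiple of $da/\sqrt{a\Pi(a)}$. Its periods and integrals continue analytically along both paths. Hence so do $Q$, $q$ and $a(x)$, with $0<|Q|<1$.

\emph{We still have $|q|<1$.} The unit circle in $x$ represents the cycle lying over the segment $[0,a_1]$. For real $p$ on our paths, $a\Pi(a)$ has constant sign on this segment, so $a(x)$ maps the unit circle exactly onto it. For small or large $|p|$, the ratios of $a_1$ to the other roots tend to $0$. Rescaling $a$ by $a_1$ in the form above then gives $a(e^{it})=a_1(\sin^2(t/2)+o(1))$. In all cases $a(x)$ is finite on the unit circle. Since $a(q)=\infty$, the point $q$ cannot reach that circle.

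\emph{The monodromy of $\sigma$.} The same description shows that $a(x)\ne p$ on the unit circle, except at the end of the first path, where $p=a_1$. Thus $|Q|<|\sigma|<1$ everywhere else. At the end of either path $\Pi(p)$ has a simple zero. So $\sigma$ has a square root branch point there, with $\sigma^2=Q^j$ for some integer $j$. The bounds on $|\sigma|$ give $j\in\{0,2\}$ for the first path and $j=1$ for the second. Going out along a path, once around its endpoint, and back replaces $\sigma$ by $Q^j/\sigma$. These two reflections generate every map $\sigma\mapsto Q^k\sigma$.

Both loops fix $Q$ and $q$. The branch points of $\rho$ on our paths are roots of
\[
\frac{\Pi(1-z)}{z^2(1-z)}=1-2z+z^2-2z^3-6z^4+z^6 .
\]
At $z=1\pm\sqrt2$ this equals $-12z-3\neq0$. We avoid its roots by the same small detours in both directions, and then the loops also fix $\rho$.

\emph{The formula continues.} The expression \eqref{eq:formula} is holomorphic in $z$ wherever \eqref{eq:H} holds, the zeros of $\phi(u)$ are simple and are not zeros of $U$, and $f(s)$ and $1+c\Omega$ are finite and nonzero. Since $|q|,|Q|<1$, locally only finitely many monomial relations can violate \eqref{eq:H}. None of these conditions fails identically, since all hold at the start. So \eqref{eq:formula} is single-valued and holomorphic, off a closed countable set, along any succession of our loops.
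\end{proof}

\subsection{Step 2: The possible poles}
Take $z$ small and close to the negative real axis. Write
\[
\lambda=-\log q,\qquad q^t=e^{-t\lambda},\qquad Q=q^{7/2}e^{-\delta},\qquad \sigma=-q^{1/2}e^{\beta}.
\]
By Lemma~\ref{lem:param}, $\delta=p+O(p^2)$ and $\beta=O(p)$. The sign of $z$ gives $\rho=q^{5/4}(1+O(z))$, so $\rho$ and $\sigma$ have opposite signs.

Let $k$ be a large multiple of $4$, and let $s=\sigma_k$. We use the coordinate
\[
\xi=2k-1-\frac{\lambda/2+2\beta}{\delta}.
\]
The fraction is asymptotic to $p^{-1}\log(1/p)$. So $\xi$ has a zero $z_k<0$ with $z_k^2\sim(\log k)/(2k)$, and $\xi'(z_k)\sim4k/z_k$. Put $\zeta=\xi'(z_k)(z-z_k)$. By Cauchy's estimates, $\xi=\zeta+O(\zeta^2/k)$ for $|\zeta|\le k^{1/2}$. The \emph{window} $\cW_k$ is the neighbourhood of $z_k$ given by
\[
|\xi|\le \lfloor k^{1/4}\rfloor+\tfrac12 .
\]
All estimates below are uniform on $\cW_k$ as $k\to\infty$, and $C$ denotes constants independent of $k$.

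In the window, $z/z_k=1+O(k^{-3/4})$. Consequently, for $m=O(k)$,
\begin{equation}\label{eq:spiral}
Q^m=q^te^{o(1)}\quad\text{for some real }t.
\end{equation}
The definition of $\xi$ gives the exact formulas
\begin{align}
\sigma_{k-j}&=-q^{7(k-j)/2+3/4}\,e^{(j-(1+\xi)/2)\delta},\label{eq:sig}\\
\sigma_m\sigma_{m'}/Q&=q^{7k-2-7n/2}\,e^{(n-\xi)\delta},\qquad\text{where } n=2k-m-m'.\label{eq:pair}
\end{align}

Condition \eqref{eq:H} fails exactly when one of the monomials
\begin{equation}\label{eq:monos}
\alpha\alpha'q/Q,\qquad \alpha/x,\qquad \alpha x/Q\qquad\bigl(\alpha,\alpha'\in\cP,\ x\in\{qs,q^2\}\bigr)
\end{equation}
equals $1$. We call this a \emph{collision}.

\begin{lemma}\label{lem:sep}
Every collision in $\cW_k$ is a relation $\sigma_m\sigma_{m'}/Q\in q^\Z$ with $m<k$ and $m'\le k$. It occurs at $\xi=2k-m-m'$, and this integer is even. On $\partial\cW_k$, all the monomials \eqref{eq:monos} are at distance at least $k^{-C}$ from $1$.
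\end{lemma}

\begin{proof}
We sort the monomials by their degree in $s$, and note that $|z|\ge1/k$.

Those of degree $-2$ are large. Those of degree $0$ have negative order in $z$, with the one exception $\rho^2q/Q=\rho/\rho^*$. This is a fixed analytic function of $z$, not identically $1$.

If a monomial of degree $\pm1$ has modulus between $1/2$ and $2$, then its exponent of $Q$ is $O(k)$. By \eqref{eq:spiral}, it is close to the negative real axis.

A monomial of degree $2$ has the form
\[
Q^N\sigma^2q^i=q^{i+1+7N/2}e^{2\beta-N\delta},\qquad N\le2k-2,\quad i\le3 .
\]
It is large if $N\le-2$. For the other values of $N$, the number $N\delta-2\beta$ is within $o(1)$ of the segment $[0,\lambda/2]$. So the monomial can be near $1$ only if this number is near an end of the segment.

Near $0$, the logarithm of the monomial is $2\beta-N\delta$. Its modulus is at least $|\delta|$, except for boundedly many $N$. For each of these it is a fixed analytic function of $p$. That function is not identically zero, since a relation $\sigma^2\in Q^\Z q^\Z$ would contradict the monodromy $\sigma\mapsto Q\sigma$.

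Near $\lambda/2$, put $n=2k-1-N\ge1$. By \eqref{eq:pair}, $n$ must be even and the logarithm is $(n-\xi)\delta$. On $\partial\cW_k$ its modulus is at least $|\delta|/2$.
\end{proof}

\subsection{Step 3: Sums along the orbit}
Put $f_m=f(\sigma_m)$, $\ep_m=\ep(\sigma_m)$ and $e_m=e(\sigma_m)=\ep_m+\ep_{m-1}$. Let $\kappa=\Res_{x=q}ab$. By \eqref{eq:approx}, $\kappa=-1+O(p)$.

\begin{lemma}\label{lem:f}
We have $f_{m+1}-f_m=2\kappa\ep_m$ and $f_0=-\frac12+O(p)$.
\end{lemma}

\begin{proof}
Let $r=ab+p^2$. It has simple poles on $qQ^\Z$ and $q^{-2}Q^\Z$, with residues $\kappa$ and $-\kappa$. We claim that
\[
r^\pm(x)=\kappa\sum_{j\ge0}\bigl(\omega(Q^jx/q)-\omega(Q^jq^2x)\bigr).
\]
Indeed, with this definition $r(x)-r^+(x)-r^-(x^*)$ has no poles and is invariant under $x\mapsto Qx$, so it is constant. Hence $G_r(x)-G_r(Qx)=\kappa(\chi(x/q)-\chi(q^2x))$, and
\[
f(x)-f(Qx)=\kappa\bigl(\ep(x/q)-\ep(q^2x)\bigr)=-2\kappa\ep(x).
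\]
Averaging over $|x|=|q|/2$ gives $r^0=1+O(p)$. Also $G_r(x)=O(x/q)$ for $|x|\le|q|/2$, so $f(q\sigma)=\frac12+O(p)$. Finally, $f(\sigma)+f(q\sigma)=r(\sigma)=O(p)$.
\end{proof}

The series for $\ep$ shows that $\ep$ and its first two derivatives in $\log x$ are uniformly bounded near the spiral $-q^{\mathbb R}$. By \eqref{eq:spiral}, this applies at $\sigma_0,\dots,\sigma_k$.

At the start of the orbit we have $\ep_0=-\frac12+O(p)$. Since $\ep(-1)=0$, we also have $\ep_{\pm1}=O(p)$. For the other end, put $\eta=-2\ep(-q^{1/4})=1+o(1)$. By the symmetries of $\ep$, its values at $-q^{3/4},-q^{5/4},-q^{7/4},-q^{9/4}$ are $-\eta/2,\eta/2,\eta/2,-\eta/2$. So \eqref{eq:sig} gives
\begin{equation}\label{eq:end}
\ep_{k-j}=\pm\tfrac12\eta+O\bigl((1+j+|\xi|)p\bigr)\qquad(0\le j\le k),
\end{equation}
with the plus sign exactly when $j\equiv1,2\pmod4$.

In between, the terms nearly cancel. Since $Q^2=q^7e^{-2\delta}$, we have $\ep_{m+2}=-\ep(e^{-2\delta}\sigma_m)$. Therefore
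\[
\ep_m+\ep_{m+2}=O(p),\qquad \ep_m+2\ep_{m+2}+\ep_{m+4}=O(p^2).
\]
Grouping terms in pairs, we find $\sum_{m=0}^{k-3}(\ep_m+\ep_{m+2})=O(p+kp^2)=O(p\log k)$. Equivalently,
\[
2\sum_{m=0}^{k-1}\ep_m=\ep_0+\ep_1+\ep_{k-2}+\ep_{k-1}+O(p\log k).
\]
With Lemma~\ref{lem:f} and \eqref{eq:end}, this yields
\begin{equation}\label{eq:sums}
f_k=-1+o(1),\qquad \mu=-p\,(1+o(1)),\qquad \sum_{m=1}^{k-1}e_m=\tfrac12\eta+O\bigl((|\xi|+\log k)p\bigr).
\end{equation}
In particular $f(s)\neq0$ on $\cW_k$. So $T_k$ is holomorphic in the window, apart from the collisions.

\subsection{Step 4: The poles do not cancel}
Let $U_j=U(q^j\sigma)$, and let $d_\pm$ be the residue of $1/\phi(u)$ at $q^{\pm1}\sigma$. These numbers are unchanged when $\sigma$ is replaced by $\sigma_m$. Set
\[
D_+=d_+\Bigl(\frac1{U_2}-\frac1{U_0}\Bigr),\qquad D_-=d_-\Bigl(\frac1{U_0}-\frac1{U_{-2}}\Bigr),\qquad D=D_++D_- .
\]
By \eqref{eq:approx} and the symmetry $a(1/x)=a(x)$, we have $u=p-x/q+O(p^2)$ near $q\sigma$, and $a=-qx(1+O(p))$ near $\sigma/q$. Moreover $u(q^2\sigma)=\frac12+O(p)$ and $u(\sigma/q^2)=O(p)$. Hence
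\begin{equation}\label{eq:D}
d_+=-2+O(p),\qquad d_-=-1+O(p),\qquad 1/U_2=-2z+O(p),\qquad D=1+O(z).
\end{equation}

Let $J=e/(\phi(u)V)$. At $x=q^{\pm1}\sigma_m$ we have $e(x)=-e_m=-e(Q/x)$, while the residue of $1/\phi(u)$ at $Q/x$ is $-d_\pm$. This gives
\begin{equation}\label{eq:respair}
\Res_{Q/x}J-\Res_xJ=D_\pm\,e_m\qquad(x=q^{\pm1}\sigma_m).
\end{equation}
For $l\ge1$, define
\[
\Psi_l=\frac1c+\oint J .
\]
Here the cycle has the poles of $e/V$ on their usual sides. It has $q^{\pm1}\sigma_m$ outside and $Q/(q^{\pm1}\sigma_m)$ inside for $m<l$, and the reverse for $m\ge l$.

\begin{lemma}\label{lem:psi}
We have $\Psi_1=-2z+O(p)$ and $\Psi_k=\Psi_1+\frac12D\eta+O\bigl((|\xi|+\log k)p\bigr)$.
\end{lemma}

\begin{proof}
By \eqref{eq:respair}, $\Psi_{l+1}-\Psi_l=De_l$. The second claim now follows from \eqref{eq:sums}.

For $l=1$, the only pole on the wrong side of the circle $|x|=|q|/2$ is $q\sigma$. On this circle, up to errors $O(p)$,
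\[
u=\frac{x}{x-q},\qquad e=\frac{q}{q-x},\qquad \frac1{\phi(u)}=-1,\qquad \frac1V=1+\frac zu .
\]
Thus $J=q/(x-q)+zq/x+O(p)$, whose mean is $-1+O(p)$. Since $e_0=-\frac12+O(p)$, we obtain
\[
\Psi_1=-\Res_{q\sigma}J+O(p)=d_+e_0/U_2+O(p)=-2z+O(p).\qedhere
\]
\end{proof}

\begin{prop}\label{prop:res}
For large $k$, the function $T_k$ is meromorphic on $\cW_k$. Its poles are simple, and they are exactly the points $\xi=n$ of the window with $n\in\{2,6,10,\dots\}$. At such a point,
\[
\lim_{\xi\to n}(\xi-n)T_k=16z_k^4\bigl(1+o(1)+O(n^3|z_k|\log k)\bigr).
\]
Here ``exactly'' is asserted for $n$ in any fixed bounded range; for larger $n$ we use only this estimate and the absence of other poles.
\end{prop}

\begin{proof}
\emph{The poles of $G=G_{r_2}$.} The only poles of $r_2$ which involve $\sigma$ are zeros of $\phi(v)$, and these remain distinct. By Lemma~\ref{lem:sep}, no inner pole of $r_2$ meets an outer pole of $r_2$ in the window. So $r_2^0$, $G$ and $G_{r_2^*}$ depend holomorphically on $z$, away from their poles in $x$.

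Let $\Phi_m=\Phi(\sigma_m)=\mu(f_m-f_k)$, and take $m<k$. By \eqref{eq:flip},
\begin{align*}
\Res_{\sigma_m}r_2^+&=-\Phi_md_+/U_0,& \Res_{\sigma_m/q^2}r_2^+&=-\Phi_md_-/U_{-2},\\
\Res_{q\sigma_m}r_2^-&=-\Phi_md_+/U_2,& \Res_{\sigma_m/q}r_2^-&=-\Phi_md_-/U_0 .
\end{align*}
Insert these in \eqref{eq:G}. The poles of $G$ of degree $1$ in $\sigma$ lie among the points $q^{-2i}\sigma_m$, with $i\ge0$ and $m<k$. For $i\ge1$ the residue is $D\Phi_m$.

Now consider $G(Q/(q^{\pm1}\sigma_{m'}))$ as a function of $\xi$, for $m'\le k$. By Lemma~\ref{lem:sep}, it can be singular only when \eqref{eq:pair} is an odd power of $q$. This means that $\xi=n\equiv2\pmod4$ and $m=2k-n-m'<k$. Its polar part is then that of
\begin{equation}\label{eq:polar}
\frac{D\,\Phi_m}{1-e^{(n-\xi)\delta}},\qquad\text{that is, of}\qquad\frac{D\,\Phi_m}{(\xi-n)\delta}.
\end{equation}

\emph{The polar part of $T_k$.} The modulus of $s/q^2$ is smaller than that of every outer point. We may therefore choose $\Gamma$ in \eqref{eq:E} with $q^{\pm1}s$ inside and $Q/(q^{\pm1}s)$ outside. Then \eqref{eq:formula} reads
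\[
\tfrac12(1+c\Omega)\,T_k=\oint_\Gamma\Lambda J-\Lambda(qs)\Psi_k-\tfrac1c(\cL r_2^*)(q^2)-\tfrac12g\Omega .
\]
The last two terms are holomorphic on $\cW_k$. In the integral, write $\Lambda=\frac12r_2^0+G(x)+G(Q/x)$ and treat the three summands separately. The first gives a holomorphic function.

Near $\xi=n$, the cycle for $G(Q/x)J$ can be pinched only at outer poles $x=q^{\pm1}\sigma_{m'}$ of $J$ with $k-n<m'<k$. The cycle for $G(x)J$ can be pinched only at the corresponding inner poles $Q/x$. Move the two cycles across these simple poles. The new integrals are holomorphic near $\xi=n$. By \eqref{eq:respair}, the residues collected add up to
\[
\sum_{k-n<m'<k}\ \sum_\pm D_\pm\,e_{m'}\,G\bigl(Q/(q^{\pm1}\sigma_{m'})\bigr).
\]
We apply \eqref{eq:polar} to this sum, and to the term $G(Q/(qs))$ of $\Lambda(qs)$. There is no pole unless $n\equiv2\pmod4$. In that case
\begin{equation}\label{eq:res}
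\lim_{\xi\to n}(\xi-n)T_k=\frac{2D\mu}{(1+c\Omega)\delta}\,W_n,\qquad
W_n=D\sum_{j=1}^{n-1}(f_{k-j}-f_k)\,e_{k-n+j}-(f_{k-n}-f_k)\Psi_k .
\end{equation}

\emph{The size of $W_n$.} At $\xi=n$ and for $1\le j\le n$, Lemma~\ref{lem:f} and \eqref{eq:end} give
\[
e_{k-j}=\eta\sin\frac{\pi j}2+O(np),\qquad f_{k-j}-f_k=-\kappa\eta\Bigl(1-\cos\frac{\pi j}2\Bigr)+O(n^2p).
\]
Since $n\equiv2\pmod4$, only odd $j$ contribute to the main term of the sum in $W_n$. These contributions alternate in sign, and the sum is $-\kappa\eta^2+O(n^3p)$. Lemma~\ref{lem:psi} now gives
\begin{align*}
W_n&=-\kappa\eta^2D+2\kappa\eta\bigl(\Psi_1+\tfrac12D\eta\bigr)+O(n^3p\log k)\\
&=2\kappa\eta\,\Psi_1+O(n^3p\log k)=4z(1+o(1))+O(n^3p\log k).
\end{align*}
The terms of order $1$ cancel, but the term of order $z$ survives. By \eqref{eq:Omega}, \eqref{eq:sums} and \eqref{eq:D}, the prefactor in \eqref{eq:res} is $4z^3(1+o(1))$.
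\end{proof}

\subsection{Step 5: No differential equation}
Proposition~\ref{prop:res} already supplies infinitely many poles. To exclude nonlinear equations, we also need a rough bound on the regular part of $T_k$.

\begin{lemma}\label{lem:bound}
On $\partial\cW_k$ we have $|T_k|\le k^C$.
\end{lemma}

\begin{proof}
Measure distances in $\C^*$ by $|dx/x|$, and put $\langle x\rangle=k+\bigl|\log|x|\bigr|$. The poles of all functions in \eqref{eq:formula} lie in $\cP\cup\cP^*$, or among at most eight further zeros of $\phi(u)\phi(v)$. There are $O(\langle x\rangle^2)$ such points within distance $1$ of $x$.

Let $r$ be a function with poles among these points, depending on $k$ and on $z\in\partial\cW_k$. Call it \emph{tame} if, for some $C$,
\[
|r(x)|\le\bigl(\langle x\rangle/d(x)\bigr)^C\qquad(x\in\C^*),
\]
where $d(x)$ is the minimum of $1$ and the distance from $x$ to the poles of $r$.

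It is enough to check this bound with the distance to all the listed points. Indeed, some circle about $x$ of radius less than $d(x)$ stays at distance at least $d(x)/\langle x\rangle^{C}$ from all of them, and the maximum principle applies. In particular, sums and products of tame functions are tame.

The functions $a$, $1/a$, $1/U$ and $1/\phi(u)$ are tame, and so are their translates by $q$. To see this, use partial fractions in $a$, invariance under $x\mapsto Qx$, the inequality $|z|\ge1/k$, and the product formula
\[
a(x)-a(y)=-a(y)\frac{\theta(q)^2}{\theta(y)^2}\cdot\frac{\theta(xy)\theta(y/x)}{\theta(qx)\theta(q/x)} .
\]
For $y=\rho$ or $q^{\pm1}\sigma$, the constant factor is a nonzero Laurent series in $z$, independent of $k$.

We claim that $\cL$ preserves tameness. Fix a point $y$. Take a disc about $0$ of radius between $1/2$ and $1$, add small discs about the inner points, and remove small discs about the outer points. Let $\Gamma$ be the boundary. By Lemma~\ref{lem:sep}, the radii can be chosen so that $\Gamma$ has length $O(k^2)$ and stays at distance at least $k^{-C}$ from $\cP\cup\cP^*\cup\{y\}$. If $r$ is tame, \eqref{eq:cauchy} then shows that $r^\pm$ are tame. It also gives
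\[
|r^\pm(y)|\le k^C|y/Q^{k+1}|\qquad\text{for }|y|\le|Q|^{k+2}.
\]
So the series \eqref{eq:G} consists of $O(\langle x\rangle)$ terms followed by a geometric tail. Since $q^{-1}\cP\subset\cP$, the point $q^nx$ is no closer to $\cP$ than $x$ is. Hence $G_r$ and $\cL r$ are tame.

As $\mu$ is bounded by \eqref{eq:sums}, it follows in turn that $f$, $\Phi$, $r_2$, $\Lambda$ and $r_3$ are tame. At each stage, the values at $qs$ and $q^2$ are at most $k^C$ by Lemma~\ref{lem:sep}. Together with \eqref{eq:Omega}, this bounds $T_k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nature}]
By Propositions~\ref{prop:formula} and~\ref{prop:branches}, $c^2T_k$ is a branch of $S$. For every large multiple $k$ of $4$, Proposition~\ref{prop:res} gives it a pole at $\xi=2$. These poles are negative real numbers which tend to $0$. All branches of a D-finite function are regular outside one finite set, so $S$ is not D-finite.

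For the last statement, regard $Y_k=c^2T_k/(16z_k^4)$ as a function of the affine coordinate $\zeta$. It has at most simple poles in the window, at points $\zeta_n=n+O(n^2/k)$ with $n=2,6,10,\dots$. The coefficient $b_n$ of $1/(\zeta-\zeta_n)$ is $O(n^3)$, and it tends to $1$ for each fixed $n$. For bounded $\zeta$, Cauchy's formula on $\partial\cW_k$ and Lemma~\ref{lem:bound} give
\[
Y_k^{(N)}(\zeta)=(-1)^NN!\sum_n\frac{b_n}{(\zeta-\zeta_n)^{N+1}}+O\bigl(k^{C-N/4}\bigr).
\]
Fix $N>\max(4,4C)$. By dominated convergence, uniformly on $|\zeta|\le1$,
\[
Y_k^{(N)}(\zeta)\longrightarrow(-1)^NN!\sum_{j\ge0}\frac1{(\zeta-2-4j)^{N+1}} .
\]
The limit is a nonzero multiple of $\psi^{(N)}\bigl((2-\zeta)/4\bigr)$, where $\psi$ is the logarithmic derivative of the Gamma function.

Suppose that $S$ is differentially algebraic. Then so is $S^{(N)}$, and its equation holds on every branch. After the affine changes of variable and of unknown, each $Y_k^{(N)}$ satisfies a nonzero polynomial differential equation whose order and total degree are bounded independently of $k$. Scale the coefficient vectors of these equations to have norm $1$, and pass to a convergent subsequence. In the limit we obtain a nonzero algebraic differential equation for $\psi^{(N)}$, and hence one for the Gamma function. This contradicts H\"older's theorem~\cite{Ho} that the Gamma function satisfies no such equation.
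\end{proof}

\section{Conclusion}
The growth rate of $F$ is a quadratic irrational because the walks between the two pointers have an explicit harmonic function at $z_c$. The complexity of the series has a different source, the sequences of poles created by iterating the kernel.

Our arguments depend on the length formula for $\{x_0,x_1\}$, and they say nothing about other generating sets. It would be interesting to know whether $F$ has a rational growth series for any finite generating set. The splitting of Lemma~\ref{lem:iter} is not specific to $F$, and it may apply to other counting problems with a kernel of genus one and weights on the boundary.

\end{document}
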